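\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dvg}{div}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\par\nobreak\smallskip}

\title[Smooth approximation of constrained deformations]{Smooth approximation of deformations with constraints on the Jacobian and on the stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

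\begin{document}

\begin{abstract}
A deformation of a solid must not reverse orientation, and mollification does not respect this requirement. We show that, in every dimension $n\ge2$ and for $n\le p<\infty$, a map in $W^{1,p}$ with non-negative Jacobian is a strong limit of smooth maps with non-negative Jacobian. The Ciarlet--Ne\v{c}as condition can be kept along the approximation, and so can the Lipschitz constant if $p=\infty$. In the plane, we settle the Lipschitz endpoint of the Ball--Evans problem with the optimal constant: every $L$-Lipschitz homeomorphism is a limit of diffeomorphisms with the same boundary values whose Lipschitz constants are at most $L+o(1)$. Nothing is assumed about the inverse. Both proofs use a grid in the deformed configuration whose cells are pushed apart so as to miss the folds of a mollified map.
\end{abstract}

\maketitle

\section{Introduction}

In nonlinear elasticity, a body occupying a domain $\Omega\subset\R^n$ is described by its deformation $f:\Omega\to\R^n$, and equilibria are sought by minimizing an energy
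$$
f\mapsto\int_\Omega W(\nabla f)\,\mathrm{d}x
$$
over a subset of $W^{1,p}(\Omega;\R^n)$. This subset encodes what the material cannot do. No part of the body can be turned inside out, so that
\begin{equation}\label{sign}
\det\nabla f\ge0\quad\text{a.e. in }\Omega .
\end{equation}
Two parts cannot occupy the same place, which is expressed either by injectivity or by the weaker condition of Ciarlet and Ne\v{c}as \cite{CN87}. Some materials also lock at a finite extension \cite{CN85}. The simplest constraint of this kind is
\begin{equation}\label{lock}
\|\nabla f\|\le L\quad\text{a.e. in }\Omega,
\end{equation}
where $\|\cdot\|$ is the operator norm.

Both in regularity theory and in numerical analysis one would like to replace an admissible deformation by a smooth or piecewise affine one that is still admissible. The convex constraint \eqref{lock} survives mollification, but \eqref{sign} and injectivity do not: the mollified map may have small folds. For homeomorphisms, the approximation question is the Ball--Evans problem \cite{Ball,Hencl}. The solutions available for it leave two cases untouched. They do not apply to general maps satisfying \eqref{sign}, and they treat finite $p$, so that they do not preserve \eqref{lock}.

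In this paper we address both cases. We prove that smooth maps are dense in the class \eqref{sign} in all dimensions whenever $p\ge n$, with or without the Ciarlet--Ne\v{c}as condition. For $n=2$, we prove that homeomorphisms satisfying \eqref{lock} can be approximated by diffeomorphisms with an arbitrarily small loss in $L$.

Our starting point is the method by which Bene\v{s}ov\'a, Campbell, Hencl and Kru\v{z}\'ik \cite{BCHK}, following De Philippis and Pratelli \cite{DPP}, approximate self-touching rods by injective ones. They place a \emph{good arrival grid} in the deformed configuration, in such a position that the rod is well behaved where it meets the grid. Injectivity is then restored piece by piece using planar topology, with almost no increase of length, and strong convergence follows from convergence of the norms. We carry this scheme over to bulk deformations. Here the folds cover a set of positive volume, which a generic grid cannot avoid. We therefore let the cells of the grid move apart until all the folds lie in the gaps between them. Closing the gaps again removes the folds and stretches almost nothing.

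The earlier results are reviewed in Section \ref{sec:back}. Section \ref{sec:main} contains our two theorems, together with examples and open problems. The proofs occupy Sections \ref{sec:proofA} and \ref{sec:proofB}.

\section{Background on approximation of deformations}\label{sec:back}

A planar homeomorphism in $W^{1,p}$ is a strong limit of diffeomorphisms. This is due to Iwaniec, Kovalev and Onninen \cite{IKO} for $1<p<\infty$ and to Hencl and Pratelli \cite{HP} for $p=1$. It was extended to monotone maps in \cite{IO}, to weak limits of homeomorphisms in \cite{DPP}, and to a class of rearrangement invariant norms in \cite{CGSS}. The idea of subdividing the target rather than the source goes back to Youngs \cite{Y}. In dimension three, the approximation of homeomorphisms for all finite $p$ is the subject of the recent preprints \cite{O1,O2}. For $n\ge4$ it fails when $p$ is small \cite{HV,CHT}.

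For $p=\infty$, convergence in norm is impossible unless $\nabla f$ is continuous. The meaningful question is whether the Lipschitz constants of the approximations can be controlled. The closest published result is that of Daneri and Pratelli \cite{DP}: a planar $L$-bi-Lipschitz map is a limit, in $W^{1,q}$ for every $q<\infty$, of $CL^{28/3}$-bi-Lipschitz diffeomorphisms. Their bound on the gradient of the approximations depends on the Lipschitz constant of $f^{-1}$. For the related problem of extending a Lipschitz embedding of the circle to a homeomorphism, Kovalev \cite{Ko} obtained a bound which does not involve the inverse and loses a universal factor. Any such loss is incompatible with \eqref{lock}.

Less is known if one assumes only \eqref{sign}. For $1<p<n$, this constraint is invisible to weak convergence, as shown by Koumatos, Rindler and Wiedemann \cite{KRW}. For $p\ge n$ it is weakly closed. To our knowledge, the density of smooth maps in this closed class has not been established in any dimension $n\ge2$. The results quoted above concern homeomorphisms and their limits, and they rest on the topology of dimensions two and three.

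Finally, we shall use the fact that a set of small measure can be flattened by an almost $1$-Lipschitz map close to the identity. This fact belongs to the circle of problems of Kolmogorov and Laczkovich. We refer to \cite{ACP} for the planar theory and to G\'asp\'ar \cite{G2} for the recent solution of Laczkovich's problem. The use of proximal maps of convex functions for such flattening appears in G\'asp\'ar's work \cite{G1}, and we claim no novelty for it. We need a version that is localized to an open set and comes with a cell structure, and we prove it in full in Lemma \ref{exist}.

\section{Main Results and Discussion}\label{sec:main}

Throughout, $n\ge2$, a domain is a connected open set, $|\cdot|$ denotes the Euclidean norm of vectors and matrices, and $\mathcal L^n$ is the Lebesgue measure. A continuous map between domains is \emph{proper} if preimages of compact sets are compact.

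\begin{definition}\label{def-adm}
A map $f\in W^{1,n}_{\rm loc}(\Omega;\R^n)$ is \emph{weakly orientation-preserving} if it satisfies \eqref{sign}. It is \emph{non-interpenetrative} if, in addition,
\begin{equation}\label{CN}
\int_\Omega\varphi(f)\det\nabla f\,\mathrm{d}x\le\int_{\R^n}\varphi\,\mathrm{d}y\qquad\text{for all }0\le\varphi\in C_c(\R^n).
\end{equation}
\end{definition}

For $p>n$, the area formula shows that \eqref{CN} holds exactly when almost every point has at most one preimage. It is then the Ciarlet--Ne\v{c}as condition. Our first result reads as follows.

\begin{thm}\label{thmA}
Let $\Omega\subset\R^n$ be a domain, let $n\le p\le\infty$, and let $f\in W^{1,p}(\Omega;\R^n)$ be weakly orientation-preserving.
\begin{enumerate}
\item Suppose that $\Omega$ is bounded and Lipschitz. If $p<\infty$, there are weakly orientation-preserving maps $f_k\in C^\infty(\overline\Omega;\R^n)$ with $f_k\to f$ in $W^{1,p}(\Omega;\R^n)$. If $p=\infty$, there are such maps with $f_k\to f$ in $W^{1,q}(\Omega;\R^n)$ for all $q<\infty$ and
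$$
\|\nabla f_k\|\le\operatorname*{ess\,sup}_\Omega\|\nabla f\|\quad\text{in }\Omega .
$$
The $f_k$ can also be chosen finitely piecewise affine instead of smooth.
\item Suppose that $p<\infty$ and that $f$ is a proper continuous map into a domain $\Omega'$, for instance a homeomorphism onto $\Omega'$. Then for every continuous $\eta:\Omega\to(0,\infty)$ there are locally piecewise affine, weakly orientation-preserving maps $f_k:\Omega\to\Omega'$ with $|f_k-f|\le\eta/k$ and $\nabla f_k\to\nabla f$ in $L^p(\Omega)$.
\end{enumerate}
In both cases, if $f$ is non-interpenetrative, then the $f_k$ can be chosen non-interpenetrative.
\end{thm}

Choosing $\eta$ to decay at $\partial\Omega$ in (2) preserves the boundary values. By (1), an energy with a continuous density $W$ of $p$-growth has the same infimum over all non-interpenetrative maps in $W^{1,p}$ as over the smooth ones or the piecewise affine ones.

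\begin{example}
Neither $p\ge n$ nor the non-strict inequality can be dropped from Theorem \ref{thmA}(1). Let $\Omega$ be the unit ball.

The map $f(x)=(-x_1,x_2,\dots,x_n)/|x|$ has zero Jacobian and lies in $W^{1,p}$ for $p<n$. If $n-1<p<n$ and smooth maps converge to $f$ in $W^{1,p}$, then a subsequence converges uniformly on some sphere about the origin. These maps eventually have degree $-1$ with respect to $0$, so they violate \eqref{sign}.

The map $f(x)=(-|x|^2,0,\dots,0)$ has zero Jacobian as well. If $g$ is smooth and uniformly close to $f$, then $\{g_1>-1/2\}$ is non-empty and compactly contained in $\Omega$. The integral of $\det\nabla g$ over this set vanishes, so $\det\nabla g$ cannot be positive almost everywhere.
\end{example}

In the plane, the same construction can be continued until it produces diffeomorphisms. We call a map $f:\Omega\to\Omega'$ between planar domains \emph{monotone} if it is continuous, proper and onto, and if the preimage of every point is connected. Every homeomorphism is monotone, but a monotone map may also squeeze continua to points. We allow the bound on the stretch to depend on the position and on the direction.

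\begin{thm}\label{thmB}
Let $\Omega,\Omega'\subset\R^2$ be domains and let $N:\Omega\times\R^2\to[0,\infty)$ be a continuous function which is a norm in its second variable. Let $f:\Omega\to\Omega'$ be monotone and locally Lipschitz, with
$$
|\nabla f(x)\xi|\le N(x,\xi)\qquad\text{for a.e. }x\in\Omega\text{ and all }\xi\in\R^2 .
$$
Then for every continuous $\eta:\Omega\to(0,\infty)$ there are $C^\infty$-diffeomorphisms $f_k$ of $\Omega$ onto $\Omega'$ such that
$$
|f_k(x)-f(x)|\le\frac{\eta(x)}k,\qquad |\nabla f_k(x)\xi|\le\Big(1+\frac1k\Big)N(x,\xi)
$$
for all $x\in\Omega$ and $\xi\in\R^2$, and $\nabla f_k\to\nabla f$ in $L^q_{\rm loc}(\Omega)$ for every $q<\infty$.
\end{thm}

The choice $N(x,\xi)=L|\xi|$ gives the Lipschitz case of the planar Ball--Evans problem.

\begin{cor}\label{corB}
Let $\Omega\subset\R^2$ be a bounded domain and let $f:\overline\Omega\to\R^2$ be $L$-Lipschitz and injective in $\Omega$. Then there are $(1+1/k)L$-Lipschitz maps $f_k:\overline\Omega\to\R^2$ which equal $f$ on $\partial\Omega$, map $\Omega$ diffeomorphically onto $f(\Omega)$, and converge to $f$ uniformly and in $W^{1,q}(\Omega;\R^2)$ for all $q<\infty$.
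\end{cor}

\begin{proof}
By invariance of domain, $f$ is a homeomorphism of $\Omega$ onto a domain. Apply Theorem \ref{thmB} with $\eta=\dist(\cdot,\partial\Omega)$, so that $f_k$ extends continuously by $f$ to $\partial\Omega$. If the segment between two points lies in $\Omega$, we integrate $\nabla f_k$ along it. Otherwise we split it at its first and last points on $\partial\Omega$, and use the Lipschitz bound of $f$ between these two points. Convergence in $W^{1,q}$ on all of $\Omega$ follows because the gradients are bounded.
\end{proof}

\begin{example}
The factor $1+1/k$ is needed. Let $\Omega=(0,1)^2$ and $f(x)=(x_1,\alpha(x_2))$, where $\alpha$ is strictly increasing, $1$-Lipschitz and not smooth. The endpoints of each horizontal unit segment are mapped to points at distance one. Hence $f$ is the only $1$-Lipschitz map with its boundary values. If neither the boundary values nor the image are prescribed, the factor is removed by rescaling $f_k$.
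\end{example}

Let us also say what we do not prove. The maps in Theorem \ref{thmA} may have zero Jacobian on a set of positive measure, although this measure tends to zero if $\det\nabla f>0$ a.e.\ and $\Omega$ is bounded. In particular, our results give no convergence of energies that blow up as $\det F\to0$. We leave the following questions open.

\begin{Problem}
Suppose that $\det\nabla f>0$ a.e.\ in Theorem \ref{thmA}(1). Can the smooth approximations be chosen with the same property?
\end{Problem}

\begin{Problem}
Does Corollary \ref{corB} hold in dimension three?
\end{Problem}

\section{Proof of Theorem \ref{thmA}}\label{sec:proofA}

We first describe the idea. Let $h$ be a smooth approximation of $f$. Since $p\ge n$, the negative part of $\det\nabla h$ is small in $L^1$. Therefore the image $Z$ of the region where $h$ reverses orientation has small volume. We cut the target into convex cells, shrink them slightly, and translate them so that they all miss $Z$. The map $\pi$ that brings the cells back and closes the gaps is almost $1$-Lipschitz, has non-negative Jacobian, and has zero Jacobian on $Z$. Thus $\pi\circ h$ satisfies \eqref{sign}.

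To work up to the boundary of an open set $U\subset\R^n$, we measure errors by a \emph{gauge} on $U$. By this we mean a $10^{-3}$-Lipschitz function $\delta:\R^n\to[0,1]$ with $\{\delta>0\}=U$. Every function $\delta_0$ on $U$ that is locally bounded below by positive constants dominates a gauge. Indeed, extend $\delta_0$ by zero and take
$$
\delta(y)=\min\Big\{1,\ \inf_{y'\in\R^n}\big(\delta_0(y')+10^{-3}|y-y'|\big)\Big\}.
$$

\begin{definition}[Good arrival grid]\label{grid}
Let $U\subset\R^n$ be open, let $Z\subset U$ be relatively closed, let $\lambda\in(0,1)$, and let $\delta$ be a gauge on $U$. Consider a finite function on $\R^n$ of the form
$$
\psi(y)=\frac\lambda2|y|^2+\sup_i\,(p_i\cdot y+c_i)
$$
with pairwise distinct vectors $p_i$. Define the \emph{cell} $C_i$ as the set where the supremum is attained at the index $i$, and put $T_i(y)=\lambda y+p_i$. We call these data a \emph{$(\lambda,\delta)$-good arrival grid for $Z$} if
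\begin{itemize}
\item[$a)$] the cells are compact convex polytopes with non-empty interior, they are contained in $U$, and they form a locally finite cover of $U$,
\item[$b)$] $|T_i(y)-y|\le\delta(y)$ for all $i$ and all $y\in C_i$,
\item[$c)$] $T_i(C_i)\cap Z=\emptyset$ for all $i$.
\end{itemize}
\end{definition}

For each open set $U$ we fix open balls $B_1,B_2,\dots$ covering $U$, such that the concentric closed balls of twice the radius lie in $U$ and form a locally finite family in $U$.

\begin{lemma}\label{exist}
Let $U$, $\lambda$ and $\delta$ be as above. There are numbers $\beta_j>0$ such that every relatively closed $Z\subset U$ with $\mathcal L^n(Z\cap B_j)<\beta_j$ for all $j$ has a $(\lambda,\delta)$-good arrival grid. If $U=\R^n$ and $\delta$ is constant, it suffices that $Z$ is compact and $\mathcal L^n(Z)<c(n)\delta^n$, where $c(n)>0$ depends only on $n$.
\end{lemma}

We use Brenier's theorem \cite{Br} in the following form. Let $A\subset\R^n$ be bounded, open and non-empty, let $\Lambda>0$, and let $\mathcal L^n(B(0,\varrho))=\Lambda\mathcal L^n(A)$. Then there is a convex function whose gradient pushes $\Lambda\mathcal L^n|_A$ forward to $\mathcal L^n|_{B(0,\varrho)}$. Replacing this function by the supremum of its supporting affine functions of slope at most $\varrho$, we may assume that it is $\varrho$-Lipschitz on $\R^n$.

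\begin{proof}[Proof of Lemma \ref{exist}]
Fix $\kappa\in(0,1)$ with $\lambda(1+\kappa)<1$ and put $\Lambda=4^n+1$.

\step{Step 1 - A potential adapted to $Z$:}
Choose non-empty open sets $Z_j$ with $Z\cap B_j\subset Z_j\subset B_j$ and $\mathcal L^n(Z_j)<\beta_j$. Let $u_j$ be the convex function given by Brenier's theorem for $A=Z_j$, normalized to vanish at the centre of $B_j$. Its Lipschitz constant tends to zero with $\beta_j$. Let $\chi_j\ge0$ be a fixed smooth function which equals one on $B_j$ and is supported in the doubled ball. In the sense of distributions,
$$
\nabla^2(\chi_ju_j)\ge\nabla\chi_j\otimes\nabla u_j+\nabla u_j\otimes\nabla\chi_j+u_j\nabla^2\chi_j .
$$
We can therefore fix $\beta_j$, independently of $Z$, so small that
$$
|\chi_ju_j|\le2^{-j},\qquad|\nabla(\chi_ju_j)|\le2^{-j}\delta/4,\qquad\nabla^2(\chi_ju_j)\ge-2^{-j}\kappa\,\mathrm{Id}.
$$
Then $u=\sum_j\chi_ju_j$ is Lipschitz on $\R^n$, $|\nabla u|\le\delta/4$ a.e., and $u+\frac\kappa2|\cdot|^2$ is convex.

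For the last assertion of the lemma, take instead one bounded open set $Z_1\supset Z$ with $0<\mathcal L^n(Z_1)<c(n)\delta^n$, and put $\chi_1=1$ and $u=u_1$. For a suitable $c(n)$, this function has the same three properties. The rest of the proof is common to both cases.

\step{Step 2 - Contact points avoid $Z$:}
Define
$$
v(y)=\max_{x\in\R^n}\Big(x\cdot y-\frac12|x|^2+u(x)\Big),\qquad y\in\R^n,
$$
and for each $y\in U$ select a maximizer $x=x(y)$. Maximality means that
\begin{equation}\label{touch}
u(x+\xi)\le u(x)+(x-y)\cdot\xi+\tfrac12|\xi|^2\qquad\text{for all }\xi\in\R^n .
\end{equation}
Together with $|\nabla u|\le\delta/4$, this gives $|x-y|\le\delta(x)/4$, and hence
\begin{equation}\label{near}
|x(y)-y|\le\delta(y)/3 .
\end{equation}

We claim that $x\notin Z_j$ for all $j$. Suppose that $x\in Z_j$. Near $x$ we have $u_j=u-\sum_{i\ne j}\chi_iu_i$, and the last sum becomes convex after adding $\frac12|\cdot|^2$. By \eqref{touch} and the convexity of $u_j$, there is a vector $q$ such that
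$$
0\le u_j(x+\xi)-u_j(x)-q\cdot\xi\le|\xi|^2\qquad\text{for small }\xi .
$$
A convex function with values in $[0,4r^2]$ on $B(x,2r)$ has slope at most $4r$ on $B(x,r)$. Thus, for small $r$, $\nabla u_j$ maps almost all of $B(x,r)\subset Z_j$ into $\overline B(q,4r)$. The push-forward property now gives $\Lambda r^n\le(4r)^n$, a contradiction.

Next, \eqref{touch} and the convexity of $u+\frac\kappa2|\cdot|^2$ imply that $u$ is differentiable at $x$ and that
$$
u(x+\xi)\ge u(x)+(x-y)\cdot\xi-\tfrac\kappa2|\xi|^2\qquad\text{for all }\xi .
$$
We test the maximum defining $v(y')$ with $x+\xi$, where $\xi=(y'-y)/(1+\kappa)$, and obtain
\begin{equation}\label{strong}
v(y')\ge v(y)+x(y)\cdot(y'-y)+\frac{|y'-y|^2}{2(1+\kappa)}\qquad\text{for all }y\in U,\ y'\in\R^n .
\end{equation}

\step{Step 3 - The cells:}
If $y$ ranges over a compact subset of $U$, then $x(y)$ stays in a compact subset of $U\setminus\bigcup_jZ_j$, and such a set has positive distance from $Z$. Hence there is a gauge $\sigma\le\delta/2$ on $U$ with
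\begin{equation}\label{sigma}
2\sigma(y)<\dist(x(y),Z)\qquad\text{for all }y\in U .
\end{equation}
Put $\gamma=\frac12\big(\frac1{1+\kappa}-\lambda\big)\in(0,\frac12)$. Choose a set $\{y_i\}\subset U$, locally finite in $U$, such that every $y\in U$ is within distance $\gamma\sigma(y)^2/2$ of some $y_i$. Define
$$
\psi_i(y)=v(y_i)+x(y_i)\cdot(y-y_i)+\frac\lambda2|y-y_i|^2,\qquad\psi=\sup_i\psi_i .
$$
By \eqref{strong},
\begin{equation}\label{upper}
\psi_i(y)\le v(y)-\gamma|y-y_i|^2\qquad\text{for all }y\in\R^n .
\end{equation}
So $\psi$ is finite and of the form required in Definition \ref{grid}, with $T_i(y)=x(y_i)+\lambda(y-y_i)$. For $i\neq j$, the affine function $\psi_i-\psi_j$ is positive at $y_i$ and negative at $y_j$, whence $p_i\ne p_j$.

Let $y\in U$ and $|y-y_j|\le\gamma\sigma(y)^2/2$. Then $|x(y_j)-x(y)|\le1$ by \eqref{near}, and \eqref{strong} yields
$$
\psi_j(y)\ge v(y)+\big(x(y_j)-x(y)\big)\cdot(y-y_j)\ge v(y)-\gamma\sigma(y)^2/2 .
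$$
Comparing with \eqref{upper}, we see that the supremum defining $\psi(y)$ is attained, and only at indices with $|y-y_i|\le\sigma(y)$. Thus the cells form a locally finite cover of $U$, and $C_i\cap U\subset\overline B(y_i,2\sigma(y_i))$. This ball is a compact subset of $U$, and $C_i$ is convex and contains $y_i$. Hence all of $C_i$ lies in the ball. By local finiteness, $C_i$ is a polytope with $y_i$ in its interior. This proves $a)$.

For $y\in C_i$ we have $|T_i(y)-y|\le\delta(y_i)/3+\sigma(y)\le\delta(y)$, which is $b)$. Finally, $|T_i(y)-x(y_i)|\le2\sigma(y_i)$, so $c)$ follows from \eqref{sigma}.
\end{proof}

We now close the gaps. Since $\psi-\frac\lambda2|\cdot|^2$ is convex, the convex conjugate $\psi^*$ is differentiable and
$$
\pi:=\nabla\psi^*:\R^n\to\R^n
$$
is $\lambda^{-1}$-Lipschitz. We have $\pi(z)=y$ exactly when $z\in\partial\psi(y)$, and by $a)$,
\begin{equation}\label{subdiff}
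\partial\psi(y)=\conv\{T_i(y):\ y\in C_i\}\qquad\text{for }y\in U .
\end{equation}

\begin{lemma}\label{pi}
For a $(\lambda,\delta)$-good arrival grid for $Z$, the map $\pi$ has the following properties.
\begin{enumerate}[\rm(i)]
\item $\pi(U)\subset U$, and $|\pi(z)-z|\le2\delta(z)$ for $z\in U$.
\item $\pi$ is locally piecewise affine in $U$.
\item Every $z\in Z$ has a neighborhood on which $\partial_\nu\pi=0$ for some fixed vector $\nu\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y=\pi(z)\in U$, then $|z-y|\le\delta(y)\le2\delta(z)$ by \eqref{subdiff} and $b)$. It follows that the open set $\pi^{-1}(U)$ is contained in $U$ and meets every component of $U$. The inequality $|\pi(z)-z|\le2\delta(z)$ passes to limits, and for $z\in U$ it implies $\pi(z)\in U$. So $\pi^{-1}(U)$ is also closed in $U$, and (i) follows.

Consider a non-empty intersection $F=\bigcap_{i\in I}C_i$. The polytope $P_I=\conv\{p_i:i\in I\}$ is orthogonal to $F$, and $\pi(\lambda y+q)=y$ for $y\in F$ and $q\in P_I$. Hence $\pi$ is affine on the polytope $\lambda F+P_I$. By (i) and \eqref{subdiff}, these polytopes form a locally finite cover of $U$. This is (ii).

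Let $z\in Z$, $y=\pi(z)$, $I=\{i:y\in C_i\}$ and $q=z-\lambda y\in P_I$. By $c)$, the point $q$ is not a vertex of $P_I$, so $q\pm\nu\in P_I$ for some $\nu\ne0$. Let $z'$ be close to $z$, and put $y'=\pi(z')$ and $q'=z'-\lambda y'$. Then $P'=\partial\psi(y')-\lambda y'$ is the face of $P_I$ on which $p\mapsto p\cdot(y'-y)$ is maximal, and $q'\in P'$ is close to $q$. The finitely many faces that do not contain $q$ have positive distance from $q$. Therefore $P'$ contains $q$, and hence also $q\pm\nu$. Near $q$, the polytope $P'$ coincides with a convex cone containing the line $q+\R\nu$. Such a cone is invariant under translations along $\nu$. Thus $q'+t\nu\in P'$ for small $|t|$, which means that $\pi(z'+t\nu)=y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We prove (1) in Steps 1--3 and (2) in Step 4.

\step{Step 1 - The folded set is small:}
Choose $h_k\in C^\infty(\R^n;\R^n)$ with $h_k\to f$ in $W^{1,p}(\Omega;\R^n)$ if $p<\infty$. If $p=\infty$, the usual construction by a partition of unity, translation and mollification gives convergence in every $W^{1,q}$, $q<\infty$, together with
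$$
\limsup_{k\to\infty}\sup_\Omega\|\nabla h_k\|\le L:=\operatorname*{ess\,sup}_\Omega\|\nabla f\| .
$$
For the piecewise affine statement, replace $h_k$ by its interpolant on a sufficiently fine standard triangulation of $\R^n$. In all cases $J_k:=\det\nabla h_k\to\det\nabla f$ in $L^1(\Omega)$, because $p\ge n$.

Let $E_k$ be the complement in $\overline\Omega$ of the set of points of $\Omega$ near which $h_k$ is smooth with non-zero Jacobian. The set $h_k(E_k)$ is compact, and it is null by the area formula. Let $m_k(y)$ be the number of preimages of $y$ in $\Omega$. Outside $h_k(E_k)$, both $m_k$ and the number of preimages with $J_k<0$ are finite and locally constant. Hence
$$
Z_k=h_k(E_k)\cup h_k(\{x\in\Omega:J_k(x)<0\})
$$
is compact, and $\mathcal L^n(Z_k)\le\int_\Omega J_k^-\,\mathrm{d}x\to0$.

\step{Step 2 - The overlapping set is small:}
If $f$ is non-interpenetrative, we add the set $\{m_k\ge2\}$ to $Z_k$, which keeps $Z_k$ compact. We have to check that $\mathcal L^n(\{m_k\ge2\})\to0$.

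Fix $\zeta\in C_c^\infty(\Omega;[0,1])$ and put $d_k(y)=\sum_{h_k(x)=y}\zeta(x)\operatorname{sgn}J_k(x)$. By the area formula and the Piola identity, every $\Xi\in C^1_c(\R^n;\R^n)$ satisfies
$$
\int_{\R^n}d_k\dvg\Xi\,\mathrm{d}y=\int_\Omega\zeta\,(\dvg\Xi)(h_k)\,J_k\,\mathrm{d}x=-\int_\Omega\Xi(h_k)\cdot(\cof\nabla h_k)\nabla\zeta\,\mathrm{d}x .
$$
So $\{d_k\}$ is bounded in $BV(\R^n)$. Moreover, $\int_{\{|y|>R\}}|d_k|\le\int_{\{|h_k|>R\}}|J_k|$ tends to zero as $R\to\infty$, uniformly in $k$, since $\{J_k\}$ is equi-integrable. Thus $\{d_k\}$ is relatively compact in $L^1(\R^n)$. For $\varphi\in C_c(\R^n)$ we have
$$
\int_{\R^n}\varphi\,d_k\,\mathrm{d}y=\int_\Omega\zeta\varphi(h_k)J_k\,\mathrm{d}x\to\int_\Omega\zeta\varphi(f)\det\nabla f\,\mathrm{d}x .
$$
Consequently $d_k$ converges in $L^1(\R^n)$, and by \eqref{CN} the limit is at most one. Since $\|m_k-d_k\|_{L^1}=\int_\Omega(|J_k|-\zeta J_k)\,\mathrm{d}x$, we conclude that
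$$
\limsup_{k\to\infty}\int_{\R^n}(m_k-1)^+\,\mathrm{d}y\le\int_\Omega(1-\zeta)\det\nabla f\,\mathrm{d}x .
$$
The right-hand side can be made arbitrarily small by the choice of $\zeta$.

\step{Step 3 - Closing the gaps:}
Take $\lambda_k\uparrow1$ and constants $\delta_k\to0$ with $\mathcal L^n(Z_k)<c(n)\delta_k^n$. For large $k$, Lemma \ref{exist} provides a $(\lambda_k,\delta_k)$-good arrival grid for $Z_k$ in $U=\R^n$. In the piecewise affine case, let $\pi_k$ be the associated map $\pi$. In the smooth case, let $\pi_k$ be a mollification of $\pi$. Since $Z_k$ is compact, we can take the radius of mollification so small that Lemma \ref{pi}(iii) remains true for $\pi_k$ and that $|\pi_k-\pi|\le\delta_k$.

In both cases $\pi_k$ is the gradient of a convex function, it is $\lambda_k^{-1}$-Lipschitz, and $|\pi_k-\mathrm{id}|\le3\delta_k$. Its Jacobian is non-negative and vanishes near $Z_k$. Put
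$$
f_k=\pi_k\circ h_k .
$$
This map is smooth or piecewise affine, respectively. Its Jacobian vanishes a.e.\ on $\Omega\cap h_k^{-1}(Z_k)$, and $J_k>0$ on the rest of $\Omega$. Hence $f_k$ satisfies \eqref{sign}. If $f$ is non-interpenetrative, then $m_k\le1$ outside $Z_k$, so that for $\varphi\ge0$
$$
\int_\Omega\varphi(f_k)\det\nabla f_k\,\mathrm{d}x\le\int_{\R^n}\varphi(\pi_k)\det\nabla\pi_k\,\mathrm{d}z\le\int_{\R^n}\varphi\,\mathrm{d}y .
$$
For the last inequality, note that the fibres of $\pi_k$ are convex. By the area formula almost all of them are countable, and thus contain at most one point.

It remains to prove the convergence. We have
$$
|f_k-h_k|\le3\delta_k,\qquad|\nabla f_k\,\xi|\le\lambda_k^{-1}|\nabla h_k\,\xi|\quad\text{for all }\xi .
$$
If $p<\infty$, it follows that $f_k\rightharpoonup f$ in $W^{1,p}$ and $\limsup_k\|\nabla f_k\|_{L^p}\le\|\nabla f\|_{L^p}$. Uniform convexity of $L^p$ gives strong convergence. If $p=\infty$, the same holds for every finite exponent, and $\limsup_k\operatorname{ess\,sup}_\Omega\|\nabla f_k\|\le L$. The case $L=0$ is trivial. Otherwise we multiply $f_k$ by suitable factors tending to one. This affects neither the sign of the Jacobian nor the number of preimages.

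\step{Step 4 - Proper maps:}
Let $U=\Omega'$ and $\lambda\in(0,1)$. Since $f$ is proper, there is a gauge $\delta$ on $\Omega'$ with $4\delta\circ f\le\eta/k$. Let $\beta_j$ be given by Lemma \ref{exist}, and consider the compact sets
\begin{equation}\label{Kj}
K_j=f^{-1}\big(\{y:\dist(y,B_j)\le\delta(y)\}\big),
\end{equation}
which form a locally finite family in $\Omega$. We mollify $f$ using a partition of unity and interpolate on a fine locally finite triangulation. This gives a locally piecewise affine $h$ with
$$
|h-f|\le\delta\circ f,\qquad\|\nabla h-\nabla f\|_{L^p}\le\frac1k,\qquad\int_{K_j}(\det\nabla h)^-\,\mathrm{d}x<\beta_j\quad\text{for all }j .
$$
By the first inequality, $h:\Omega\to\Omega'$ is proper and $h^{-1}(B_j)\subset K_j$. Let $Z$ be the image of the union of the closed simplices on which $\det\nabla h<0$. It is closed in $\Omega'$ and $\mathcal L^n(Z\cap B_j)<\beta_j$. Take a $(\lambda,\delta)$-good arrival grid for $Z$ and put $f_k=\pi\circ h$.

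By Lemma \ref{pi}, $f_k$ is locally piecewise affine, satisfies \eqref{sign}, and $|f_k-f|\le4\delta\circ f$. Letting $\lambda\to1$ as $k\to\infty$, we obtain $\nabla f_k\to\nabla f$ in $L^p$ as in Step 3. The linear homotopy between $f$ and $f_k$ is proper, so these maps have the same degree $d$, and
$$
\int_\Omega\varphi(f_k)\det\nabla f_k\,\mathrm{d}x=d\int_{\Omega'}\varphi\,\mathrm{d}y\qquad\text{for }\varphi\in C_c(\Omega').
$$
In the limit, the same identity holds for $f$. If $f$ satisfies \eqref{CN}, then $d\le1$, and so every $f_k$ satisfies \eqref{CN}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec:proofB}

We start again from a smooth approximation $h$ and a good arrival grid. Over the interior of each cell, $\pi\circ h$ is already a diffeomorphism. It remains to repair it over the edges and over the vertices.

Over a typical point of an edge, the fibre of $\pi\circ h$ consists of one arc and possibly some closed curves. We discard the closed curves and tear the arc apart in the direction normal to the edge. The new normal component can be made as small as we like, so this costs almost nothing in the gradient. At that stage we have a diffeomorphism onto the complement of small discs. By the Jordan curve theorem, the missing parts of $\Omega$ are topological discs too. We fill them in arbitrarily, and then remove the uncontrolled gradient by shrinking their images.

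Besides Ehresmann's fibration theorem, we use three classical facts.
\begin{itemize}
\item Real-analytic maps are dense among $C^1$ maps on an open set in the fine $C^1$ topology \cite{Wh}.
\item A real-analytic function takes only finitely many values on the critical points lying in a given compact set \cite{SS}.
\item (Smooth Schoenflies theorem.) Let $D$ be a closed disc, and let $\Phi$ be a smooth embedding of a neighborhood of $\partial D$ into $\R^2$ which sends the inner side of $\partial D$ to the inner side of $\Phi(\partial D)$. Then some diffeomorphism of $D$ onto the closed region bounded by $\Phi(\partial D)$ agrees with $\Phi$ near $\partial D$.
\end{itemize}
We also need two standard properties of monotone maps.

\begin{lemma}\label{mono}
Let $f:\Omega\to\Omega'$ be monotone and locally Lipschitz.
\begin{enumerate}[\rm(i)]
\item Possibly after a reflection of the target, $f$ has degree one and satisfies \eqref{sign}.
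\item If $D\subset\Omega'$ is a closed disc and $\Gamma\subset f^{-1}(D)$ is a Jordan curve, then the region bounded by $\Gamma$ is contained in $f^{-1}(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the area formula, the fibre over almost every $y\in\Omega'$ is finite and consists of points where $f$ is differentiable with non-zero Jacobian. Being non-empty and connected, such a fibre is a single point, and the sign of the Jacobian there is the degree of $f$. We may assume that the degree is one. Then $f(\{\det\nabla f<0\})$ is null, and (i) follows from the area formula.

A closed surjection with connected fibres has connected preimages of connected sets. So $f^{-1}(\Omega'\setminus D)$ is connected, and it misses one of the two components of $\R^2\setminus\Gamma$. Call that component $O$. The set $O\cap\Omega=O\cap f^{-1}(D)$ is non-empty, open, and closed in $O$. Hence $O$ is contained in the compact set $f^{-1}(D)$, and in particular it is the bounded component.
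\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $f$ has degree one. Fix $\eps\in(0,1/4)$ and a gauge $\delta$ on $U=\Omega'$, and put $\lambda=1/(1+\eps)$. Let $\beta_j$ be given by Lemma \ref{exist} and $K_j$ by \eqref{Kj}.

\step{Step 1 - Choice of the grid:}
We mollify $f$ using a partition of unity and then approximate in the fine $C^1$ topology. Since the bound on $\nabla f$ is convex and $N$ is continuous, this gives a real-analytic $h:\Omega\to\R^2$ with
\begin{equation}\label{h}
|h-f|\le\delta\circ f,\qquad|\nabla h(x)\xi|\le(1+\eps)N(x,\xi),\qquad\|\nabla h-\nabla f\|_{L^2(\Omega)}\le\eps .
\end{equation}
By Lemma \ref{mono}(i), we can also require $\int_{K_j}(\det\nabla h)^-\,\mathrm{d}x<\beta_j$ for all $j$. The map $h:\Omega\to\Omega'$ is proper and has degree one.

The regular values of $h$ with exactly one preimage form an open subset of $\Omega'$. Let $Z$ be its complement in $\Omega'$. Then
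\begin{equation}\label{diffeo}
h:h^{-1}(\Omega'\setminus Z)\to\Omega'\setminus Z\quad\text{is a diffeomorphism.}
\end{equation}
As the degree is one, a regular value in $Z$ has a preimage with negative Jacobian. Thus $\mathcal L^2(Z\cap B_j)<\beta_j$, and we may fix a $(\lambda,\delta)$-good arrival grid for $Z$, with the associated map $\pi$.

An \emph{edge} is a segment $e=C_i\cap C_j$ of positive length. The vector $p_j-p_i$ is normal to $e$ and points into $C_j$. For each edge we fix the order of $i,j$ and use Cartesian coordinates $(s,t)$ in which $e=I_e\times\{0\}$ and $C_j\subset\{t\ge0\}$. Then
$$
T_i^{-1}\circ T_j(s,t)=(s,t+d),\qquad d=|p_j-p_i|/\lambda>0 .
$$
In these coordinates we write
$$
\hat h=T_i^{-1}\circ h=(h_1,h_2).
$$
The set $T_i(I_e\times[0,d])$ is the gap between the two displaced copies of $e$. It lies in $\Omega'$ by $b)$, so $\hat h^{-1}(I_e\times[0,d])$ is compact. On the critical points in this compact set, $h_1$ takes finitely many values $s$. We \emph{mark} the corresponding points $(s,0)\in e$, as well as the endpoints of $e$.

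The set $V$ of all marked points of all edges is locally finite in $\Omega'$. For $a\in V$ choose $0<r_a\le\eps\delta(a)$ so that the discs $\overline B(a,r_a/\eps)$ are pairwise disjoint. Put
$$
D_a=\overline B(a,r_a),\qquad Y=\Omega'\setminus\bigcup_{a\in V}D_a,\qquad Y'=\Omega'\setminus\bigcup_{a\in V}\overline B(a,r_a/2).
$$
The sets $Y\subset Y'$ are open and connected.

\step{Step 2 - Tearing apart the fibres over the edges:}
Let $a=(s_0,0)$ and $a'=(s_1,0)$, with $s_0<s_1$, be consecutive marked points of an edge $e=C_i\cap C_j$. Put
$$
I=[s_0+r_a/4,\ s_1-r_{a'}/4],\qquad Q=I\times[-\tau,\tau],\qquad\hat Q=I\times[-\tau,d+\tau].
$$
We choose $\tau>0$, depending on $I$, so small that the following hold. The rectangles $Q$ are pairwise disjoint. Each $Q$ lies in the interior of $C_i\cup C_j$ and satisfies $\tau\le\min_Q\delta$. Its two vertical sides lie in $B(a,r_a/2)$ and $B(a',r_{a'}/2)$, respectively. Then every point of $Y'$ is interior to a cell or to one of the rectangles.

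By $c)$ and \eqref{diffeo}, $\hat h$ is a diffeomorphism over a neighborhood of the two strips $I\times[-\tau,0]$ and $I\times[d,d+\tau]$. Over $I\times[0,d]$ we have $\nabla h_1\ne0$, since $I\times\{0\}$ contains no marked point. Hence $X=\hat h^{-1}(\hat Q)$ is a compact surface with corners, and $h_1:X\to I$ is a submersion. It maps each of the two boundary arcs $X\cap\{h_2=-\tau\}$ and $X\cap\{h_2=d+\tau\}$ diffeomorphically onto $I$.

By Ehresmann's theorem, $X$ is diffeomorphic over $I$ to $I\times\Sigma$, where $\Sigma$ is a compact one-dimensional manifold with exactly two boundary points. We construct the trivialization from a vector field that is tangent to the level sets of $h_2$ near the preimages of the two strips. In that region, $h_2$ then depends only on the variable in $\Sigma$.

The manifold $\Sigma$ consists of one arc $\Sigma_0$ and finitely many circles. Let $S\subset X$ correspond to $I\times\Sigma_0$. The preimages of the two strips are connected and contain the two boundary arcs, so they lie in $S$. Along each arc $\{s\}\times\Sigma_0$, the function $h_2$ increases with non-zero derivative from $-\tau$ to $0$ on an initial closed subarc, and from $d$ to $d+\tau$ on a final closed subarc. We extend it from these two subarcs to a smooth function $\tilde h_2$ of the variable in $\Sigma_0$ with nowhere vanishing derivative. Then
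$$
(h_1,\tilde h_2):S\to\hat Q
$$
is a diffeomorphism, and $\tilde h_2=h_2$ outside the compact set $S_0=\{0\le\tilde h_2\le d\}$.

Next, choose a smooth bijection $\theta:[-\tau,d+\tau]\to[-\tau,\tau]$ with $0<\theta'\le1$, such that $\theta(t)=t$ near $-\tau$ and $\theta(t)=t-d$ near $d+\tau$. Its derivative on $[0,d]$ may be an arbitrarily small constant. We take it so small that
$$
|\nabla(\theta\circ\tilde h_2)(x)\cdot\xi|\le\eps N(x,\xi)\qquad\text{for }x\in S_0,\ \xi\in\R^2 .
$$
The map $G=(h_1,\theta\circ\tilde h_2)$ is a diffeomorphism of $S$ onto $Q$. On $S\setminus S_0$ we have $|\nabla G\,\xi|\le|\nabla\hat h\,\xi|$ because $\theta'\le1$. On $S_0$ we have $|\nabla G\,\xi|\le|\nabla h_1\cdot\xi|+\eps N(\cdot,\xi)$.

We now define $\Phi:Y'\to\Omega$ by
$$
\Phi(y)=\begin{cases}G^{-1}(y)&\text{if $y$ lies in a rectangle }Q,\\ h^{-1}(T_i(y))&\text{if $y\in C_i$ lies in no rectangle.}\end{cases}
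$$
Over a neighborhood of the lower side of $Q$ we have $G=T_i^{-1}\circ h$, and over a neighborhood of the upper side $G=T_j^{-1}\circ h$. The vertical sides do not meet $Y'$. Hence $\Phi$ is a smooth local diffeomorphism.

By \eqref{subdiff}, the point $y^*=\pi(h(\Phi(y)))$ equals $y$ if $y$ lies in no rectangle. If $y\in Q$, then $y^*$ is a point of $Q$ with the same coordinate $s$. Since the rectangles are disjoint and each $G$ is injective, it follows that $\Phi$ is injective. Moreover, $|y^*-y|\le2\delta(y)$ and $|h(\Phi(y))-y^*|\le\delta(y^*)$. Together with \eqref{h}, this gives
\begin{equation}\label{close}
|f(\Phi(y))-y|\le5\delta(y)\qquad\text{for }y\in Y'.
\end{equation}
The estimates for $G$ and the definition of $\Phi$ show that
\begin{equation}\label{grad}
|\nabla\Phi^{-1}(x)\xi|\le(1+\eps)|\nabla h(x)\xi|+\eps N(x,\xi)\qquad\text{for }x\in\Phi(Y').
\end{equation}

\step{Step 3 - Filling in the discs:}
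Let $a\in V$. By \eqref{close}, the smooth Jordan curve $\Gamma_a=\Phi(\partial D_a)$ lies in $f^{-1}(\overline B(a,7\delta(a)))$. By Lemma \ref{mono}(ii), so does the closed region $\Delta_a$ bounded by it.

The small disjoint discs $D_{a'}$ cannot cover the circle $\partial B(a,20\delta(a))$, so this circle contains a point $y\in Y$. By \eqref{close}, $\Phi(y)\notin\Delta_a$. The set $\Phi(Y)$ is connected and misses $\Gamma_a$, and therefore it lies outside $\Delta_a$. Every other curve $\Gamma_{a'}$ is in the closure of $\Phi(Y)$ and misses $\Gamma_a$, so it lies outside $\Delta_a$ too. Hence the regions $\Delta_a$ are pairwise disjoint and disjoint from $\Phi(Y)$. It also follows that $\Phi$ sends the inner side of $\partial D_a$ to the inner side of $\Gamma_a$.

Using the smooth Schoenflies theorem, we redefine $\Phi$ in each $D_a$ as a diffeomorphism onto $\Delta_a$, without changing it near $\partial D_a$. We obtain an injective local diffeomorphism $\Phi:\Omega'\to\Omega$ with
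\begin{equation}\label{close2}
|f(\Phi(y))-y|\le9\delta(y)\qquad\text{for }y\in\Omega'.
\end{equation}
By \eqref{close2}, $\Phi$ is proper. Its image is thus open and closed in $\Omega$, and $\Phi$ is a diffeomorphism onto $\Omega$. Estimate \eqref{grad} holds outside $\bigcup_a\Delta_a$.

\step{Step 4 - Shrinking the discs and conclusion:}
For $a\in V$, choose a smooth diffeomorphism $\varrho_a$ of $[0,r_a/\eps]$ such that
$$
\varrho_a(r)=\mu_ar\ \text{ on }[0,r_a],\qquad\varrho_a(r)=r\ \text{ near }r_a/\eps,\qquad0<\varrho_a'\le1+2\eps .
$$
Since $1/(1-\eps)<1+2\eps$, this is possible with $\mu_a>0$ arbitrarily small. We take $\mu_a$ so small that $\mu_a|\nabla\Phi^{-1}(x)\xi|\le\eps N(x,\xi)$ on the compact set $\Delta_a$. Define
$$
\rho(y)=a+\varrho_a(|y-a|)\frac{y-a}{|y-a|}\qquad\text{for }y\in B(a,r_a/\eps),
$$
with $\rho(a)=a$, and put $\rho(y)=y$ outside these discs. Then $\rho$ is a diffeomorphism of $\Omega'$ with $\|\nabla\rho\|\le1+2\eps$ and $|\rho(y)-y|\le2\delta(y)$.

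The map $g=\rho\circ\Phi^{-1}$ is a diffeomorphism of $\Omega$ onto $\Omega'$. By \eqref{close2}, \eqref{grad} and the choice of $\mu_a$, everywhere in $\Omega$ we have
\begin{equation}\label{final}
|g-f|\le12\,\delta\circ f,\qquad|\nabla g\,\xi|\le(1+2\eps)\big((1+\eps)|\nabla h\,\xi|+\eps N(\cdot,\xi)\big).
\end{equation}
Given $k$, choose $\eps$ with $(1+2\eps)((1+\eps)^2+\eps)\le1+1/k$. Since $f$ is proper, we can choose $\delta$ with $12\,\delta\circ f\le\eta/k$. By \eqref{h} and \eqref{final}, the resulting map $f_k=g$ satisfies both pointwise estimates of the theorem.

Finally, let $B$ be a disc compactly contained in $\Omega$. On $B$, the maps $f_k$ converge uniformly to $f$ and have uniformly bounded gradients. By \eqref{h} and \eqref{final},
$$
\limsup_{k\to\infty}\|\nabla f_k\|_{L^2(B)}\le\|\nabla f\|_{L^2(B)} .
$$
Hence $\nabla f_k\to\nabla f$ strongly in $L^2(B)$, and by boundedness in $L^q(B)$ for every $q<\infty$.
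\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei, D. Preiss, Structure of null sets in the plane and applications, in: \textit{European Congress of Mathematics}, Eur. Math. Soc., Z\"urich, 2005, 3--22.

\bibitem{Ball} J. M. Ball, Singularities and computation of minimizers for variational problems, in: \textit{Foundations of Computational Mathematics}, London Math. Soc. Lecture Note Ser. 284, Cambridge Univ. Press, 2001, 1--20.

\bibitem{BCHK} B. Bene\v{s}ov\'a, D. Campbell, S. Hencl, M. Kru\v{z}\'ik, Non-interpenetration of rods derived by $\Gamma$-limits, arXiv:2402.05601.

\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \textit{Comm. Pure Appl. Math.} \textbf{44} (1991), 375--417.

\bibitem{CGSS} D. Campbell, L. Greco, R. Schiattarella, F. Soudsk\'y, Diffeomorphic approximation of planar Sobolev homeomorphisms in rearrangement invariant spaces, \textit{ESAIM Control Optim. Calc. Var.} \textbf{27} (2021), Paper No. 90.

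\bibitem{CHT} D. Campbell, S. Hencl, V. Tengvall, Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian, \textit{Adv. Math.} \textbf{331} (2018), 748--829.

\bibitem{CN85} P. G. Ciarlet, J. Ne\v{c}as, Unilateral problems in nonlinear, three-dimensional elasticity, \textit{Arch. Ration. Mech. Anal.} \textbf{87} (1985), 319--338.

\bibitem{CN87} P. G. Ciarlet, J. Ne\v{c}as, Injectivity and self-contact in nonlinear elasticity, \textit{Arch. Ration. Mech. Anal.} \textbf{97} (1987), 171--188.

\bibitem{DP} S. Daneri, A. Pratelli, Smooth approximation of bi-Lipschitz orientation-preserving homeomorphisms, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{31} (2014), 567--589.

\bibitem{DPP} G. De Philippis, A. Pratelli, The closure of planar diffeomorphisms in Sobolev spaces, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{37} (2020), 181--224.

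\bibitem{G1} A. G\'asp\'ar, On a question of Kolmogorov, arXiv:2501.00415.

\bibitem{G2} A. G\'asp\'ar, Solution of Laczkovich's Lipschitz mapping problem, arXiv:2610.38834.

\bibitem{Hencl} S. Hencl, Ball--Evans approximation problem: recent progress and open problems, arXiv:2502.01336.

\bibitem{HP} S. Hencl, A. Pratelli, Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms, \textit{J. Eur. Math. Soc.} \textbf{20} (2018), 597--656.

\bibitem{HV} S. Hencl, B. Vejnar, Sobolev homeomorphism that cannot be approximated by diffeomorphisms in $W^{1,1}$, \textit{Arch. Ration. Mech. Anal.} \textbf{219} (2016), 183--202.

\bibitem{IKO} T. Iwaniec, L. V. Kovalev, J. Onninen, Diffeomorphic approximation of Sobolev homeomorphisms, \textit{Arch. Ration. Mech. Anal.} \textbf{201} (2011), 1047--1067.

\bibitem{IO} T. Iwaniec, J. Onninen, Monotone Sobolev mappings of planar domains and surfaces, \textit{Arch. Ration. Mech. Anal.} \textbf{219} (2016), 159--181.

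\bibitem{KRW} K. Koumatos, F. Rindler, E. Wiedemann, Orientation-preserving Young measures, \textit{Q. J. Math.} \textbf{67} (2016), 439--466.

\bibitem{Ko} L. V. Kovalev, Optimal extension of Lipschitz embeddings in the plane, \textit{Bull. Lond. Math. Soc.} \textbf{51} (2019), 622--632.

\bibitem{O1} OpenAI, Strong diffeomorphic approximation in three dimensions for $1\le p\le2$, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, Strong diffeomorphic approximation in three dimensions for $p>2$, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{SS} J. Sou\v{c}ek, V. Sou\v{c}ek, Morse--Sard theorem for real-analytic functions, \textit{Comment. Math. Univ. Carolin.} \textbf{13} (1972), 45--51.

\bibitem{Wh} H. Whitney, Analytic extensions of differentiable functions defined in closed sets, \textit{Trans. Amer. Math. Soc.} \textbf{36} (1934), 63--89.

\bibitem{Y} J. W. T. Youngs, Homeomorphic approximations to monotone mappings, \textit{Duke Math. J.} \textbf{15} (1948), 87--94.

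\end{thebibliography}

\end{document}
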